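\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
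\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Dynamic cohesive fracture in nonlinear elasticity]{On the free boundary problem of dynamic cohesive fracture for nonlinear elasticity in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local-in-time existence and uniqueness for a Barenblatt cohesive crack which runs along a prescribed surface in a three-dimensional hyperelastic body. The data are compatible and nondegenerate, and the initial speed of the front is subcritical, which near an isotropic natural state means below the Rayleigh speed. The front stays smooth, and the deformation gradient is $\frac12$-H\"older continuous up to it. There is no viscosity, no symmetry and no restriction on the mode of opening, and the surface may separate two different anisotropic materials.

The solution is too rough for the classical theory of quasilinear hyperbolic systems, and the linearized cohesive law has a stiffness which blows up at the front. We solve the linearized problem in a weighted energy space, after rotating the unknown along the direction of opening. The front is then found by a Nash--Moser argument in which its displacement removes the square root singularity.
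\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the propagation of a cohesive crack along a given surface in a hyperelastic body. The motion obeys the free boundary problem
\begin{equation}\label{eq:main}
\begin{cases}
\rho\,\partial_t^2y=\operatorname{div}W_F(x,\nabla y)+b&\quad\text{in }\Omega_\pm,\\
\tau=h&\quad\text{on }\partial\Omega,\\
[\tau]=0&\quad\text{on }\Sigma,\\
\tau=\phi'(x,|[y]|)\,[y]/|[y]|&\quad\text{on }\cC(t):=\{x\in\Sigma:[y](t,x)\neq0\},\\
|\tau|\le\sigma&\quad\text{on }\Sigma\setminus\cC(t),\\
(y,\partial_ty)|_{t=0}=(y_0,y_1)&\quad\text{in }\Omega_\pm,
\end{cases}
\end{equation}
where the traction $\tau$ and the strength $\sigma$ are
\[
\tau=W_F(x,\nabla y)n,\qquad \sigma(x)=\phi'(x,0)>0 .
\]
Here $\Omega_-\Subset\Omega\subset\R^3$ are smooth bounded domains, $\Sigma=\partial\Omega_-$ and $\Omega_+=\Omega\setminus\overline{\Omega_-}$. The unit normal $n$ points into $\Omega_+$ on $\Sigma$ and outwards on $\partial\Omega$. The unknown $y$ is the deformation, and $[y]=y^+-y^-$ is its jump across $\Sigma$. The density $\rho>0$ and the stored energy $W(x,F)$ are smooth up to $\Sigma$ from either side, for $F$ in an open set of matrices. The loads $b,h$ are smooth, and so is the cohesive energy $\phi(x,g)$, $g\ge0$, whose $g$-derivative is $\phi'$. The set $\cC(t)$ is the \emph{crack}, and its boundary $\Gamma(t)$ is the \emph{front}.

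The law $\eqref{eq:main}_4$--$\eqref{eq:main}_5$ goes back to Barenblatt \cite{Bar} and Dugdale \cite{Dug}, and at finite deformations it underlies cohesive finite element computations \cite{OP}. It contains no equation of motion for the front. The front has to move in such a way that the stress remains bounded, see \cite{Fr}.

Much is known when inertia is neglected. Quasistatic brittle evolutions in nonlinear elasticity were constructed by Dal Maso, Francfort and Toader \cite{DFT}. For cohesive energies we refer to Dal Maso and Zanini \cite{DZ}, who prescribe the crack path, and to the recent work of Crismale and Friedrich \cite{CF}. In the static scalar case with a flat $\Sigma$, Caffarelli, Cagnetti and Figalli \cite{CCF} proved that minimizers are $C^{1,1/2}$ and that the front is $C^{1,\alpha}$ near its nondegenerate points.

The dynamic theory is less developed. Dal Maso and Larsen \cite{DL} solved the wave equation outside a given growing crack, and Dal Maso, Larsen and Toader \cite{DLT} coupled linear elastodynamics with Griffith's criterion along a prescribed curve. Dynamic cohesive models were proposed by Larsen and Slastikov \cite{LS}. Thomas and Zanini \cite{TZ} treated cohesive interfaces between viscoelastic bodies. The closest result to ours is that of Negri and Scala \cite{NS}, who allow the threshold $\eqref{eq:main}_5$ and obtain solutions with an energy identity for antiplane displacements with Kelvin--Voigt viscosity. These existence theorems concern linear equations in the bulk, and those for cohesive laws do not describe the front.

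Their compactness methods do not extend to \eqref{eq:main}, because multidimensional nonlinear elastodynamics has no existence theory for weak solutions, even without a crack. The classical theory \cite{HKM,SN} does not apply either. It needs $y\in H^s$ with $s>7/2$ and a boundary condition of a single type, whereas the opening of a cohesive crack behaves like
\begin{equation*}\tag{$*$}
|[y]|\sim \operatorname{dist}(x,\Gamma(t))^{3/2},
\end{equation*}
so that $y\notin H^{5/2}$. To our knowledge, neither existence nor uniqueness was known for \eqref{eq:main} with a nonlinear stress and a moving front. We prove both, locally in time, for fronts of the type $(*)$ with subcritical speed.

\medskip
\underline{\emph{Methodology}.}
We fix the front by a change of variables, denote by $r$ the distance to it, and write $[y]=ge$ with $|e|=1$. A solution of the linearized problem with a fixed front contains a term of size $r^{1/2}$. Its gradient is unbounded, so it cannot be inserted into $W$. By $(*)$, a displacement of the front produces a term of the same shape, and we choose the displacement which cancels the two. This costs derivatives, and leads to the Nash--Moser theorem with quadratic error of Zehnder \cite{Ze} and Hamilton \cite{Ha}. Schaeffer \cite{Sc} used a Nash--Moser argument for the elliptic obstacle problem. The cancellation of $r^{1/2}$ by moving a curve that carries $r^{3/2}$ is the mechanism in Donaldson's work \cite{Do} on multivalued harmonic functions, and the formula for the variation of the front is that of Alinhac's good unknown \cite{Al}.

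Three further difficulties are specific to \eqref{eq:main}. First, the linearized cohesive energy contains the term
\begin{equation*}\tag{$*1$}
\int_{\cC}\frac{\phi'}{g}\,|\Pi[w]|^2,\qquad \frac{\phi'}g\sim r^{-3/2},
\end{equation*}
where $\Pi$ is the projection onto $e^\perp$. This term is not controlled in $H^1$, and $\Pi$ depends on time and is only H\"older continuous. We rotate the unknown so that $\Pi$ is constant near the front, and include $(*1)$ in the energy space. We then construct a Galerkin solution, estimate tangential derivatives, and recover weighted normal derivatives from the equation, in the order used for vacuum boundaries in \cite{CS,LWX}. The term $(*1)$ locks two components of the jump at the front. As a result there is only one square root singularity, and one scalar displacement suffices to remove it. It does not oscillate even for two different materials, for the same algebraic reason as in Comninou's model of the interface crack \cite{Co}.

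Second, $(*1)$ has a sign only if $g>0$, and this is not an open condition in the space where we iterate. We therefore linearize at a corrected state, which satisfies $(*)$ and differs from the given state by a term linear in the residual.

Third, two solutions may have different fronts and different directions of opening. We compare them by a relative energy in the sense of \cite{Da}, with the time derivative replaced by a covariant derivative which follows the direction of the traction.

\medskip
\underline{\emph{Outline of the paper}.}
Section \ref{sec:results} contains the reformulation and the statements, and Section \ref{sec:prelim} the functional setting. The behavior of solutions near the front is analyzed in Section \ref{sec:ell}, and is used in Section \ref{sec:approx} to build an approximate solution. Section \ref{sec:lin} treats the linearized problem. Existence and uniqueness are proved in Sections \ref{sec:exist} and \ref{sec:uniq}. In Section \ref{sec:data} we construct admissible data.

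\section{Reformulation and Main Results}\label{sec:results}

\subsection{Fixing the front}
Let $\cC\subset\Sigma$ be an open set which is bounded by a smooth closed curve $\Gamma\ne\emptyset$, possibly disconnected, and lies on one side of it. Put $\cD=\Sigma\setminus\overline\cC$ and $Q_\pm=(0,T)\times\Omega_\pm$. Let $\Phi_t$ be a smooth family of diffeomorphisms of $\overline\Omega$ preserving $\Omega_\pm$, with $\Phi_0=\mathrm{id}$. We write $\partial=(\partial_t,\nabla)=(\partial_\alpha)_{0\le\alpha\le3}$, sum over repeated indices, and set
\[
u(t,x)=y(t,\Phi_t(x)),\qquad
\cW(t,x,\partial u)=\det\nabla\Phi_t\ \Big(W(\cdot,\nabla y)-\frac\rho2|\partial_ty|^2\Big)\circ\Phi_t .
\]
We compose $b,h,\phi,\sigma$ with $\Phi_t$, multiply them by the volume or surface Jacobian, and keep their names. The traction becomes $\tau=n_j\cW_{p_j}$. If $\cC(t)=\Phi_t(\cC)$, the equalities in \eqref{eq:main} say that $[u]=0$ on $\cD$ and that $z=(u,g,e)$ solves
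\begin{equation}\label{eq:P}
\cP(z):=\Big(-\partial_\alpha\cW_{p_\alpha}-b,\ \ \tau-h,\ \ [\tau],\ \ \tau^--\phi'(g)e,\ \ [u]-ge,\ \ \tfrac12(|e|^2-1)\Big)=0 .
\end{equation}
The first three components live in $\Omega_\pm$, on $\partial\Omega$ and on $\Sigma$, and the last three on $\cC$. The remaining requirements are $g>0$ on $\cC$ and $|\tau|\le\sigma$ on $\cD$. For convenience we extend $\phi$ smoothly to $g<0$, and we extend $W$ to all matrices from a neighborhood of the range of $\nabla y_0$.

\subsection{The conormal spaces}
Near $E=[0,T]\times\Gamma$ we use coordinates $(\eta,\xi)\in E\times\R^2$. Here $\xi_2$ is the signed distance to $\Sigma$, positive in $\Omega_+$, and $\xi_1$ is the signed distance in $\Sigma$ from the nearest point of $\Sigma$ to $\Gamma$, positive in $\cC$. Let $r=|\xi|$ near $E$, extended smoothly and positively elsewhere. For a small $r_0$ we fix a cutoff $0\le\zeta(\xi)\le1$, equal to $1$ for $r\le r_0$ and to $0$ for $r\ge2r_0$.

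Let $\sD$ run through a finite set of generators of the smooth vector fields on $[0,T]\times\overline\Omega$ which are tangent to $E$. Near $E$ these fields are generated by $\partial_\eta$ and $\xi_a\partial_{\xi_b}$. For $s\in\R$ let $\cA^s$ be the space of pairs of functions, smooth on $\overline{Q}_\pm\setminus E$, such that
\begin{equation}\label{eq:norm}
|w|_k=\sum_{|\alpha|\le k}\sup r^{-s}|\sD^\alpha w|<\infty\qquad\text{for all }k.
\end{equation}
We define $\cA^s(\Sigma)$, $\cA^s(\cC)$, $\cA^s(\cD)$ in the same way; these functions also depend on $t$. Throughout the paper,
\[
\delta\in(\tfrac13,\tfrac12)\ \text{ is a fixed irrational number},\qquad \cB=\zeta\,C^\infty(E)\oplus\cA^\delta .
\]
The two sides of an element of $\cB$ may have different values on $E$. The spaces $\cB(\Sigma)$ and $\cB(\cC)$ are defined likewise.

\begin{definition}
A \emph{regular motion} is a deformation $y$ such that, for some $\cC$ and $\Phi$,
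\begin{gather*}
u-\zeta\,(c_0+c_1\xi_1+c_2^\pm\xi_2)\in\cA^{1+\delta}\quad\text{with }c_0,c_1,c_2^\pm\in C^\infty(E),\qquad [u]=0\ \text{ on }\cD,\\
[u]=ge\ \text{ on }\cC\quad\text{with }g\in\cA^{1+\delta}(\cC),\quad e\in\cB(\cC),\quad |e|=1 .
\end{gather*}
\end{definition}

These conditions are invariant under diffeomorphisms which preserve $t$, $\Omega_\pm$ and $\cC$. They therefore depend on $\Phi$ only through the sets $\Phi_t(\cC)$. We denote by $m$ the unit conormal of $\Gamma$ in $\Sigma$ pointing out of $\cC$, and by $V=\partial_t\Phi|_{t=0}\cdot m$ the initial speed of the front. We write $H^1=H^1(\Omega_+)\times H^1(\Omega_-)$.

\begin{definition}
The data $(y_0,y_1)$ are \emph{admissible} if they are the initial values of a regular motion with the following properties.
\begin{enumerate}
\item[(A1)] \emph{Compatibility.} $\partial_t^k\cP(z)=0$ at $t=0$ for all $k\ge0$.
\item[(A2)] \emph{Nondegeneracy.} At $t=0$, $g\ge c\,r^{3/2}$ on $\cC$ for some $c>0$, and $|\tau|<\sigma$ on $\cD$.
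\item[(A3)] \emph{Subcritical speed.} There are $c,C>0$ and a smooth vector field $X$ on $\overline\Omega$, tangent to $\Sigma$ and $\partial\Omega$, with $X\cdot m=V$ on $\Gamma$, such that for all $w\in H^1$
\[
\int_\Omega\big(W_{FF}(x,\nabla y_0)\nabla w:\nabla w-\rho|X\cdot\nabla w|^2\big)\ge c\|w\|_{H^1}^2-C\|w\|_{L^2}^2 .
\]
\end{enumerate}
\end{definition}

\subsection{Main results}

\begin{theorem}[Existence]\label{th:exist}
For admissible data there are $T>0$ and a regular motion $y$ which solves \eqref{eq:main} on $[0,T]$. The front $\Gamma(t)$ is a smooth curve which depends smoothly on $t$, and
\[
y\in C^{1,1/2}(\overline Q_\pm)\cap H^2(Q_\pm).
\]
Conditions {\rm(A2)} and {\rm(A3)} hold at every time. With $d=\operatorname{dist}(x,\Gamma(t))$, there are smooth positive functions $a_1,a_2$ on the moving front such that
\begin{equation}\label{eq:laws}
|[y]|=a_1d^{3/2}+O(d^{1+2\delta})\ \text{ on }\cC(t),\qquad
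\sigma-|\tau|=a_2d^{1/2}+O(d^{2\delta})\ \text{ on }\Sigma\setminus\cC(t).
\end{equation}
\end{theorem}

We call any solution of \eqref{eq:main} in $C^1(\overline Q_\pm)\cap H^2(Q_\pm)$ a \emph{strong solution}. Nothing is assumed about its crack.

\begin{theorem}[Uniqueness and stability]\label{th:uniq}
The solution $y$ of Theorem \ref{th:exist} is the only strong solution on $[0,T]$ with its data. Moreover there are $\eps_0,C>0$ with the following property. If $\tilde y$ is a strong solution with the same loads and $\|\tilde y-y\|_{C^1(\overline Q_\pm)}\le\eps_0$, then for $0\le t\le T$
\begin{multline*}
\|(\tilde y-y)(t)\|_{H^1}^2+\|\partial_t(\tilde y-y)(t)\|_{L^2}^2\\
\le C\big(\|\tilde y_0-y_0\|_{H^1}^2+\|\tilde y_1-y_1\|_{L^2}^2+\|[\tilde y_0-y_0]\|_{L^1(\Sigma)}\big).
\end{multline*}
\end{theorem}

The last result provides admissible data. The motion $y^*$ in it need not satisfy any equation in the bulk.

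\begin{theorem}[Admissible data]\label{th:data}
Let $\cC$ and $\Phi$ be given. Let $y^*$ be smooth on $\overline Q_\pm$ and satisfy $\eqref{eq:main}_2$, {\rm(A3)} and
\begin{equation}\label{eq:star}
[y^*]=g^*\pi,\qquad W_F(x,\nabla y^*)^\pm n=\phi'(x,g^*)\pi\qquad\text{on }\Sigma .
\end{equation}
Here $g^*\ge0$ and $\pi$ are smooth, $\operatorname{supp}g^*(t)\subset\Phi_t(\cC)$, $|\pi|=1$ on $\Phi_t(\cC)$ and $|\pi|<1$ on $\Phi_t(\cD)$. Then $(y^*,\partial_ty^*)|_{t=0}$ is a limit in $C^1(\overline\Omega_\pm)\times C^0(\overline\Omega_\pm)$ of admissible data with crack $\cC$ and speed $V$. If $V>0$ and $\partial_tg^*\ge0$, these data can be chosen so that
\begin{equation}\label{eq:mono}
\partial_t|[y]|\ge c\,r^{1/2}\qquad\text{on }\cC\text{ at }t=0,\quad\text{for some }c>0.
\end{equation}
\end{theorem}

\subsection{Remarks}

\begin{remark}
Suppose that $y=x$ is stress free, and that both materials are isotropic there, with positive shear and bulk moduli and Rayleigh speeds $c_R^\pm$. On a half-space the linearized elastic energy is at least $\rho c_R^2\int|\nabla_{\rm tan}w|^2$. By Korn's inequality and a partition of unity, (A3) holds if $|V|<\min c_R^\pm$ on $\Gamma$ and $\nabla y_0$ is sufficiently close to $I$.

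Suppose also that $h=0$ and that $\sup|\phi'|$ and $\|g^*\|_{C^1}$ are small. Then the traction conditions in \eqref{eq:star} can be solved for the normal derivatives of $y^*$ by the implicit function theorem, and extension to a thin collar gives $y^*$ close to $x$ in $C^1$. So for a small enough strength, every smooth front with every sub-Rayleigh speed occurs in Theorem \ref{th:exist}.
\end{remark}

\begin{remark}
Condition (A1) is necessary for a regular solution to exist. It holds at the final time of any regular solution: extend $u,g,e$ in $t$, normalize $e$, and correct $u^+$ by the operator $\cE$ of Section \ref{sec:prelim}. Theorem \ref{th:exist} can thus be applied again, as long as (A2) and (A3) hold.
\end{remark}

\begin{remark}
Irreversibility is not imposed in \eqref{eq:main}. However, the proof shows that $r^{-1/2}(\partial_t|[y]|)\circ\Phi\in\cA^0(\cC)$, so \eqref{eq:mono} persists for a short time. The opening then increases at every point of the crack, and $y$ also solves the irreversible models, whatever their law of unloading. Similarly, if the opening initially has a positive component along the deformed normal, uniformly on $\cC$ after normalization, this remains so by continuity. We allow $\phi'$ to vanish for large openings, so the crack may have a traction free part. We do not treat nucleation, or the selection of the surface $\Sigma$.
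\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and weighted inequalities}
A function is \emph{flat} if all its $t$-derivatives vanish at $t=0$. A subscript $0$ on a space denotes its flat elements. The elements of $\bigcap_s\cA^s$ are the functions smooth on $\overline Q_\pm$ which vanish to infinite order on $E$.

Let $x'$ be the point of $\Sigma$ nearest to $x$, and let $\chi$ be a cutoff with small support, equal to $1$ near $0$. The operator
\[
\cE k(t,x)=k(t,x')\,\chi\big(\xi_2/r(x')\big)
\]
maps $\cA^s(\Sigma)$ to $\cA^s$, and both traces of $\cE k$ equal $k$. Functions on $\cC$ are first extended by zero to $\cD$. We extend $\zeta c+k\in\cB(\Sigma)$ or $\cB(\cC)$ by $\zeta c+\cE k\in\cB$.

For $w\in H^1$ and $\eps>0$ we have
\begin{gather}
\int_\Omega r^{\delta-2}|w|+\int_\Sigma r^{\delta-1}|w^\pm|\le C\|w\|_{H^1},\label{eq:H1}\\
\|r^{\delta-1}w\|_{L^2(\Omega)}+\|w^\pm\|_{L^2(\Sigma)}\le\eps\|\nabla w\|_{L^2}+C_\eps\|w\|_{L^2}.\label{eq:H2}
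\end{gather}
Indeed, on each half disc $\eta=\text{const}$ the embedding and the trace map from $H^1$ into $L^p$ are compact for all $p<\infty$. Apply H\"older's inequality there and integrate along $\Gamma$.

\subsection{Tame maps}
We use the terminology of \cite{Ha}. A map between graded Fr\'echet spaces is \emph{smooth tame} if it is smooth, and if it and each of its derivatives locally satisfy estimates $|\mathcal F(x)|_k\le C_k(1+|x|_{k+k_0})$ for all $k$, with $k_0$ independent of $k$. Such maps are closed under composition. We need two results.

\begin{theorem}[{\cite[Theorems II.3.1.1 and III.3.3.1]{Ha}}]\label{th:NM}
{\rm(a)} If a smooth tame family of linear maps is invertible, and the family of inverses is continuous and satisfies tame estimates, then the family of inverses is smooth tame.

{\rm(b)} Let $P(x,q)$ be a smooth tame map from an open subset of a product of tame spaces to a tame space, with $P(\bar x,\bar q)=0$. Suppose that there are smooth tame maps $\mathcal V(x,q)F$, linear in $F$, and $\mathcal Q(x,q)\{F',F\}$, bilinear in $(F',F)$, such that
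\begin{equation}\label{eq:NM}
D_xP(x,q)\,\mathcal V(x,q)F=F+\mathcal Q(x,q)\{P(x,q),F\}.
\end{equation}
Then $P(x,q)=0$ has a solution $x$ for every $q$ near $\bar q$.
\end{theorem}

All the spaces below are tame. In the variables $(\eta,\log r,\arg\xi)$, the space $r^{-s}\cA^s$ consists of the functions with bounded derivatives on a manifold with corners and a cylindrical end. By a partition of unity and Seeley's extension operator it is a tame direct summand of a finite product of copies of $C_b^\infty(\R^4)$, which is tame by the Littlewood--Paley decomposition. The conditions of flatness and of zero jump on $\cD$ define tame direct summands, by Seeley's extension in $t$ and by $\cE$. The same description gives the interpolation inequality
\begin{equation}\label{eq:interp}
|v|_i|w|_j\le C(|v|_{i+j}|w|_0+|v|_0|w|_{i+j}).
\end{equation}
Hence the product $\cA^s\times\cA^{s'}\to\cA^{s+s'}$, the derivative $\partial:\cA^s\to\cA^{s-1}$, and composition with a smooth function on $\cA^0$ or on $\cB$ are smooth tame.

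\subsection{The nonlinear operator and its linearization}
Put
\begin{align*}
\cX^s&=\{Z=(w,\gamma,\omega)\in\cA^s\times\cA^s(\cC)\times\cA^{s-1}(\cC):\ [w]=0\text{ on }\cD\},\\
\cY^s&=\cA^{s-2}\times C^\infty([0,T]\times\partial\Omega)\times\cA^{s-1}(\Sigma)\times\cA^{s-1}(\cC)\times\cA^s(\cC)\times\cA^{s-1}(\cC).
\end{align*}
With all coefficients in $C^\infty(E)$, let
\[
\cT^0=\{\zeta(c_0,0,0)\},\quad \cT^1=\{\zeta(c_1\xi_1+c_2^\pm\xi_2,0,c_3)\},\quad \cK=\{\zeta(0,0,k_3,k_4,0,k_6)\}.
\]
Note that $\cT^1\subset\cX^1$ and $\cK\subset\cY^1$. Our three main spaces are
\[
\cX=\cT^0\oplus\cT^1\oplus\cX^{1+\delta},\qquad \cZ=\cT^0\oplus\cX^\delta,\qquad \cY=\cK\oplus\cY^{1+\delta}.
\]
Regular motions lie in $\cX$. The larger space $\cZ$ admits the square root singularity.

For small $f\in C^\infty(E)$ we move the front by $\Psi_f(\eta,\xi)=(\eta,\xi_1+\zeta(\xi)f(\eta),\xi_2)$. We also allow an additional load $q=(q_1,q_2,q_3,q_4,0,0)$, where $q_1$ is smooth on $\overline Q_\pm$, $q_2$ on $[0,T]\times\partial\Omega$, and $q_3,q_4$ on $[0,T]\times\Sigma$. Define
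\begin{equation}\label{eq:Pf}
P(z,f,q)=\big(\cP(z\circ\Psi_f^{-1})-q\big)\circ\Psi_f .
\end{equation}
If $z\in\cX$ then $\partial u$ and $e$ are of class $\cB$. So $P$ is a smooth tame map with values in $\cY$. Its derivative $L=D_zP$ is
\begin{equation}\label{eq:L}
\begin{aligned}
LZ=\big(&-\kappa^{-1}\partial_\alpha(A^{\alpha\beta}\partial_\beta w),\ \ Bw,\ \ [Bw],\\
&\ (Bw)^--\phi''\gamma e-\phi'\omega,\ \ [w]-\gamma e-g\omega,\ \ e\cdot\omega\big),
\end{aligned}
\end{equation}
where $Bw=\kappa^{-1}n_jA^{j\beta}\partial_\beta w$. Here $\kappa$ is the Jacobian of $\Psi_f$, which on $\Sigma$ equals the surface Jacobian. The matrices $A^{\alpha\beta}=(A^{\beta\alpha})^T\in\cB$ form the Hessian of the Lagrangian $\cW$ pulled back by $\Psi_f$.

We choose $\Phi$ with $\partial_t\Phi|_{t=0}=X$. This is possible: take the flow of a field, tangent to $\Sigma$ and $\partial\Omega$, which equals $X$ at $t=0$ and whose conormal component on the front is the speed of the front. For $f=0$ and $t=0$, condition (A3) then gives
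\begin{equation}\label{eq:Gar}
A^{00}\le-c,\qquad \int_\Omega A^{jk}\partial_kw\cdot\partial_jw\ge c\|w\|_{H^1}^2-C\|w\|_{L^2}^2\quad(1\le j,k\le3).
\end{equation}
These inequalities are stable under uniformly small changes of $A$.

On $E$ let $C_\pm^{ab}=\kappa^{-1}A^{jk}\partial_j\xi_a\partial_k\xi_b$, and let $e_0$ be the value of $e$. Concentrating $w$ at a point of $\Gamma$ in \eqref{eq:Gar}, with slow variation along $\Gamma$, we get
\begin{equation}\label{eq:coer}
\int_{\pm\xi_2>0}C^{ab}_\pm\partial_{\xi_b}w\cdot\partial_{\xi_a}w\ge c\int_{\pm\xi_2>0}|\nabla_\xi w|^2,\qquad w\in C_c^\infty(\R^2).
\end{equation}
In the rest of this section and in Section \ref{sec:ell} we assume only \eqref{eq:coer} and $e_0\ne0$. The \emph{normal operator} acts in $\xi$, with $\eta$ as a parameter:
\[
NZ=\big(-C^{ab}\partial_{\xi_a}\partial_{\xi_b}w,\ 0,\ [B_0w],\ (B_0w)^--\sigma\omega,\ [w]-\gamma e_0,\ e_0\cdot\omega\big),\qquad B_0=C^{2b}\partial_{\xi_b}.
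\]

\begin{lemma}\label{le:basic}
Let $z\in\cX$. Then $L$ maps $\cX^s$ to $\cY^s$ and $\cX$ to $\cY$. Moreover:
\begin{enumerate}
\item[(i)] $LZ-N(\zeta Z)\in\cY^{s+\delta}$ for $Z\in\cX^s$.
\item[(ii)] $P(z+Z)-P(z)-N(\zeta Z)\in\cY^{s+\delta}$ for $Z\in\cX^s$, $s\ge1+\delta$.
\item[(iii)] For every $k\in\cK$ there is $Z\in\cT^1$ with $LZ-k\in\cY^{1+\delta}$.
\item[(iv)] For a smooth scalar function $\theta$, the commutator $[L,\theta]$ maps $\cZ$ to $\cY$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mapping properties are read off \eqref{eq:L}. For (i), note that the coefficients differ from their values on $E$ by elements of $\cA^\delta$, that $\partial_\eta$ does not lower the weight, and that $\phi''\gamma e\in\cA^s$ and $g\omega\in\cA^{s+\delta}$. Part (ii) follows by integrating (i) along the segment from $z$ to $z+Z$, on which $N$ does not change. For (iii) use (i) with $s=1$. Choose $c_3$ to match $k_6$, then $c_2^-$ to match $k_4$, and then $c_2^+$ to match $k_3$; the matrices $C^{22}_\pm$ are invertible by \eqref{eq:coer}. In (iv), $w\in\cB$. The first component of the commutator is a sum of terms $\partial(A\,\partial\theta\,w)$ and $\partial\theta\,A\,\partial w$, which lie in $\cA^{\delta-1}$. The third and fourth are traces of elements of $\cB$, and the last two vanish.
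\end{proof}

\noindent\textbf{Dependence on parameters.} In Lemma \ref{le:basic} and in Section \ref{sec:ell}, each conclusion is obtained from the hypotheses by a formula made of products, derivatives, smooth substitutions, traces and the operators $G_s$ below. These are smooth tame operations. Therefore, if the objects in the hypotheses are smooth tame functions of a parameter, with values in the stated spaces, then so are the objects in the conclusions.

\section{Elliptic Estimates near the Front}\label{sec:ell}

\subsection{The model problem}
Fix $\eta$ and consider $NZ=F$ on $\R^2\setminus\{0\}$. Let $\Pi_0$ be the projection onto $e_0^\perp$. The unknowns $\gamma$ and $\omega$ are determined algebraically by $w$ and $F$. What remains is a transmission problem for $w$, in which the following quantities are prescribed on $\xi_2=0$:
\begin{equation}\label{eq:model}
[B_0w]\ \text{ and }\ \Pi_0[w]\ \text{ for }\xi_1\ne0,\qquad e_0\cdot[w]\ \text{ for }\xi_1<0,\qquad e_0\cdot(B_0w)^-\ \text{ for }\xi_1>0 .
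\end{equation}
After a reflection this is a boundary value problem in a sector of angle $\pi$. A \emph{power solution} with exponent $\lambda\in\mathbb C$ is a solution of $NZ=0$ with $w=r^\lambda\sum_l(\log r)^lw_l(\arg\xi)$, the sum being finite.

\begin{lemma}\label{le:model}
The problem \eqref{eq:model} is elliptic, and all exponents of nonzero power solutions lie in $\frac12\mathbb Z$. If $H$ is a power solution with exponent $1$, then $\zeta H$ has the form of an element of $\cT^1$. For $\lambda=\frac12,\frac32$ the power solutions are the multiples of one real homogeneous solution $S_\lambda$, which has $\gamma=r^\lambda$ and depends smoothly on the coefficients. For $S_{3/2}$,
\begin{equation}\label{eq:sign}
e_0\cdot B_0w=-\tfrac32\,\mathfrak z\,r^{1/2}\quad\text{on }\{\xi_2=0,\ \xi_1<0\},\qquad\text{with }\mathfrak z>0.
\end{equation}
\end{lemma}

\begin{proof}
We use the Stroh formalism, see \cite{Ti}. By \eqref{eq:coer}, the solutions $e^{i\xi_1}k(\xi_2)$ of the bulk equation which decay in $\pm\xi_2>0$ form a three-dimensional space, and are determined by their boundary values. So they equal $e^{i(\xi_1+\xi_2\Lambda_\pm)}c$, where $\Lambda_\pm$ has its spectrum in $\pm\operatorname{Im}>0$ and
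\[
C^{22}\Lambda^2+(C^{12}+C^{21})\Lambda+C^{11}=0 .
\]
The growing solutions correspond to $\overline\Lambda_\pm$. They are independent of the decaying ones, so $\Lambda_\pm-\overline\Lambda_\pm$ is invertible. Define $\sZ_\pm$ by $C_\pm^{21}+C_\pm^{22}\Lambda_\pm=\pm i\sZ_\pm$. By integration by parts, $\bar c\cdot\sZ_\pm c$ is the energy per unit length of the decaying solution. Hence $\sZ_\pm$ are Hermitian and positive, and so is $\sZ=(\sZ_+^{-1}+\sZ_-^{-1})^{-1}$. Since $e_0$ is real,
\[
\mathfrak z:=e_0\cdot\sZ e_0=e_0\cdot\overline\sZ e_0>0 .
\]
We note that
\begin{equation}\label{eq:alg}
\sZ_+c_++\sZ_-c_-=0\ \text{ and }\ c_+-c_-=\alpha e_0\quad\text{imply}\quad \sZ_+c_+=-\sZ_-c_-=\alpha\sZ e_0 .
\end{equation}
For a decaying solution with zero data, the last condition on either half-line forces $\alpha=0$. This is the Lopatinskii condition, so the problem is elliptic.

For $\lambda\ne0$, the solutions of the bulk equation which are homogeneous of degree $\lambda$ are
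\[
w^\pm=(\xi_1+\xi_2\Lambda_\pm)^\lambda c_\pm+(\xi_1+\xi_2\overline\Lambda_\pm)^\lambda d_\pm ,
\]
because these take arbitrary Cauchy data on the positive $\xi_1$-axis. On $\xi_2=0$,
\begin{align*}
w^\pm&=(\xi_1+i0)^\lambda c_\pm+(\xi_1-i0)^\lambda d_\pm,\\
(B_0w)^\pm&=\pm i\lambda\big((\xi_1+i0)^{\lambda-1}\sZ_\pm c_\pm-(\xi_1-i0)^{\lambda-1}\overline\sZ_\pm d_\pm\big).
\end{align*}
As new unknowns take the pair $\sZ_+c_++\sZ_-c_-$, $\overline\sZ_+d_++\overline\sZ_-d_-$, the pair $\Pi_0(c_+-c_-)$, $\Pi_0(d_+-d_-)$, and the coefficients $\alpha,\alpha'$ of $e_0$ in $c_+-c_-$ and $d_+-d_-$. The twelve homogeneous conditions \eqref{eq:model} are then block triangular. The conditions on $[B_0w]$ and $\Pi_0[w]$ involve only the first two pairs. They give five $2\times2$ blocks, each with determinant a nonzero multiple of $\sin\pi\lambda$. By \eqref{eq:alg} the last block is
\[
\lambda\mathfrak z(\alpha-\alpha')=0,\qquad e^{i\pi\lambda}\alpha+e^{-i\pi\lambda}\alpha'=0 .
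\]
Thus for $\lambda\neq0$ the characteristic determinant is $\sin^5(\pi\lambda)\cos(\pi\lambda)$ times a nonvanishing analytic function. The order of its zero is the dimension of the space of power solutions. For $\lambda=1$ this dimension is five. It is exhausted by the functions $c_1\xi_1+c_2^\pm\xi_2$, which have nine parameters and must satisfy four conditions. For $\lambda=\frac12,\frac32$ the dimension is one. The choice $\alpha=\alpha'=\frac12$ gives $S_\lambda$, and \eqref{eq:sign} follows from the formula for $B_0w$.
\end{proof}

We recall the theorem of Kondrat'ev \cite{Ko}, in the H\"older version of Maz'ya and Plamenevskii \cite{MP}. Consider a homogeneous elliptic boundary value problem with constant coefficients in a plane sector. Measure a function of weight $s$ by the supremum over $\varrho>0$ of the $C^{k,1/2}$ norm of $\varrho^{-s}w(\varrho\,\cdot)$ on $\{1\le r\le2\}$, and measure the data with the corresponding weights and orders. If no exponent has real part $s$, the problem has a bounded inverse $G_s$ in these norms, for every $k\ge2$. If the data have two such weights $s<s'$, then $G_sF-G_{s'}F$ is a finite sum of power solutions with $s<\operatorname{Re}\lambda<s'$.

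By Lemma \ref{le:model} this applies to $N$ for all $s\notin\frac12\mathbb Z$. For each $k$, the operator $G_s$ is a smooth function of the finite-dimensional parameter $\mathbf c=(C_\pm,\sigma,e_0)$ in the operator norm. Hence the norm of order $k$ of $\partial_\eta^jG_s(\zeta F)$ is at most
\[
C\sum_{i\le j}(1+\|\mathbf c\|_{C^{j-i}(E)})\,|F|_{i+k+1}.
\]
By \eqref{eq:interp} this is a tame estimate. The derivatives in $\mathbf c$ are compositions of the form $-G_s\dot NG_s$, so $G_s$ is smooth tame. We put
\begin{equation}\label{eq:G}
\cG_sF=\zeta\,G_s(\zeta F).
\end{equation}
Then $\cG_s$ maps $\cY^s$ to $\cX^s$, and $N(\zeta\cG_sF)=F$ near $E$. It preserves flatness, because $t$ is only a parameter.

\subsection{Expansions at the front}

\begin{lemma}\label{le:step}
Let $s<s'\le s+\delta$ with $s,s'\notin\frac12\mathbb Z$. Let $Z\in\cX^s$, and assume that $LZ\in\cY^{s'}$ or, equivalently, that $N(\zeta Z)\in\cY^{s'}$. Then $Z-\zeta H\in\cX^{s'}$, where $H$ is a family of power solutions, smooth in $\eta$, with exponent in $(s,s')$. If this interval contains no exponent, then $H=0$.
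\end{lemma}

\begin{proof}
The equivalence is Lemma \ref{le:basic}(i). Put $F=N(\zeta Z)$. Then $\zeta Z=G_sF$, and with $H=G_sF-G_{s'}F$ we have $Z-\zeta H=(1-\zeta^2)Z+\zeta G_{s'}F$.
\end{proof}

The coefficients of $H$ are recovered from its values on $r=1$, so they too depend smoothly and tamely on parameters.

\begin{lemma}\label{le:K}
Let $Z\in\cZ$ and $LZ\in\cY$. Then the limit $K[Z]=\lim_{r\to0}r^{-1/2}\gamma$ exists and belongs to $C^\infty(E)$. If $K[Z]=0$, then $Z\in\cX$.
\end{lemma}

\begin{proof}
Since $L\cT^0\subset\cY$, we may assume that $Z\in\cX^\delta$. Our choice of $\delta$ gives
\[
\delta<\tfrac12<2\delta<1<3\delta<1+\delta<\min(4\delta,\tfrac32).
\]
Lemma \ref{le:step} with the weights $\delta,2\delta$ yields $Z-\zeta K[Z]S_{1/2}\in\cX^{2\delta}$. Let $K[Z]=0$. By Lemma \ref{le:basic}(iii) we can subtract an element of $\cT^1$ so that $LZ\in\cY^{1+\delta}$. Lemma \ref{le:step} with the weights $2\delta,3\delta$ gives $Z-\zeta H\in\cX^{3\delta}$ with $\zeta H\in\cT^1$. Since $NH=0$, Lemma \ref{le:basic}(i) shows that $L(\zeta H)\in\cY^{1+\delta}$. A last application, with the weights $3\delta,1+\delta$, gives $Z-\zeta H\in\cX^{1+\delta}$.
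\end{proof}

\begin{lemma}\label{le:32}
Let $z\in\cX$ and $P(z,f,q)\in\cK\oplus\cY^{1+2\delta}$. Then there is $a\in C^\infty(E)$ such that
\begin{equation}\label{eq:32}
z-\zeta aS_{3/2}\in\cT^0\oplus\cT^1\oplus\cX^{1+2\delta}.
\end{equation}
In particular $g-\zeta ar^{3/2}\in\cA^{1+2\delta}(\cC)$, and $r^{-3/2}g\in\cA^0(\cC)$. If $f=0$, $q=0$ and the $\cK$-component of $P$ vanishes, then
\begin{equation}\label{eq:12}
\sigma^2-|\tau^-|^2-3\zeta\sigma\mathfrak z\,a\,r^{1/2}\in\cA^{2\delta}(\cD).
\end{equation}
\end{lemma}

\begin{proof}
Write $z=z_p+z'$ with $z_p\in\cT^0\oplus\cT^1$ and $z'\in\cX^{1+\delta}$. The components of $P(z_p)$ are smooth and the fifth vanishes, so $P(z_p)\in\cK\oplus\cY^2$. By Lemma \ref{le:basic}(ii), $P(z)$ and $P(z_p)$ have the same $\cK$-component, and $N(\zeta z')\in\cY^{1+2\delta}$. Lemma \ref{le:step} gives \eqref{eq:32}. In the last case $|e_0|=1$, and near $E$ Taylor's formula gives $\tau^-=\sigma e_0+aB_0w$ modulo $\cA^{2\delta}$, where $w$ is the first component of $S_{3/2}$. Now use \eqref{eq:sign}.
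\end{proof}

\section{Construction of an Approximate Solution}\label{sec:approx}

In this section $f=0$.

\begin{lemma}\label{le:Borel}
Let $z\in\cX$ satisfy \eqref{eq:coer}, $|e_0|=1$ and $\cP(z)\in\cY^s$, where $s=1+j\delta$ with an integer $j\ge1$. Then there is $Z\in\cX^s$ such that $\cP(z+Z)$ vanishes to infinite order on $E$. If $\cP(z)$ is flat, so are $Z$ and $\cP(z+Z)$.
\end{lemma}

\begin{proof}
Put $z_0=z$, $Z_i=-\cG_{s+i\delta}\cP(z_i)$ and $z_{i+1}=z_i+Z_i$. The weights are irrational, and all $z_i$ have the same normal operator. By Lemma \ref{le:basic}(ii), $\cP(z_i)\in\cY^{s+i\delta}$ for every $i$. If $\eps_i\to0$ fast enough, the series $Z=\sum_i\zeta(\xi/\eps_i)Z_i$ converges, and $z+Z-z_i\in\cX^{s+i\delta}$ for every $i$. Then $\cP(z+Z)\in\bigcap_i\cY^{s+i\delta}$. Each step preserves flatness.
\end{proof}

Wherever $e\neq0$, we can in addition make the last two components of $\cP$ vanish. To do so, replace $e$ by $e/|e|$ and then add $\cE(ge-[u])$ to $u^+$. Both changes vanish to infinite order on $E$, and they are flat if $\cP$ is flat.

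\begin{proposition}\label{pr:approx}
For admissible data and small $T$ there are $\bar z=(\bar u,\bar g,\bar e)\in\cX$ with these data, and a flat smooth load $\bar q$, such that $P(\bar z,0,\bar q)=0$. At $\bar z$ the inequalities \eqref{eq:Gar} hold on $[0,T]$, and
\begin{equation}\label{eq:hyp}
\begin{gathered}
\mu:=r^{-3/2}g\in\cA^0(\cC),\qquad \mu\ge c,\qquad |e|\ge c,\\
\phi'(g)\ge c\quad\text{and}\quad \big|e/|e|+e_*\big|\ge c\qquad\text{on }\cC\cap\{r\le2r_1\},
\end{gathered}
\end{equation}
for some $c,r_1>0$ and a constant unit vector $e_*$.
\end{proposition}

\begin{proof}
Start from the motion in (A1), for which $\cP(z)\in\cY_0$. In its $\cK$-component, $k_6=0$ and $k_3,k_4$ are flat. They are smooth functions of $\eta$ and of the coefficients $c_2^\pm$. Their derivative in $c_2^\pm$ is invertible, as in Lemma \ref{le:basic}(iii). For small $T$, the implicit function theorem gives a flat change of $c_2^\pm$ after which $k_3=k_4=0$. Now apply Lemma \ref{le:Borel} and the remark following it, reducing $T$ so that $e\ne0$. This gives $\bar z$. We put $\bar q=\cP(\bar z)$, with $\bar q_4$ extended by zero to $\cD$.

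By Lemma \ref{le:32}, $\mu\in\cA^0(\cC)$. So $\partial_t\mu$ is bounded, and (A2) gives $\mu\ge c$ for small $T$. The smooth curve $e_0(0,\Gamma)$ omits some point $-e_*$ of the sphere. The other assertions follow by continuity.
\end{proof}

\section{The Linearized Problem}\label{sec:lin}

\begin{proposition}\label{pr:lin}
Assume \eqref{eq:Gar} on $[0,T]$ and \eqref{eq:hyp}. Then $L:\cZ_0\to\cY_0^\delta$ is bijective. If $z\in\cX$, $f$ and $\mu\in\cA^0(\cC)$ are smooth tame functions of a parameter, then $L^{-1}$ is a smooth tame family.
\end{proposition}

The proof occupies this section. We solve $LZ=F$ for $F\in\cY^\delta_0$.

\subsection{The weak formulation}
Put $\omega_1=F_6e/|e|^2$, $w_1^+=\cE(F_5+g\omega_1)$ and $w_1^-=0$. After subtracting $(w_1,0,\omega_1)\in\cX_0^\delta$ we may assume that $F_5=F_6=0$. If $\Pi$ is the orthogonal projection onto $e^\perp$, the last two equations then say that
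\begin{equation}\label{eq:go}
\gamma=e\cdot[w]/|e|^2,\qquad \omega=\Pi[w]/g .
\end{equation}
Multiply the first equation by $\kappa\varphi$, where $[\varphi]=0$ on $\cD$ and $\varphi$ has compact support in $0<t<T$. We obtain
\begin{equation}\label{eq:weak}
\begin{aligned}
&\int_0^T\!\!\int_\Omega A^{\alpha\beta}\partial_\beta w\cdot\partial_\alpha\varphi+\int_0^T\!\!\int_\cC\kappa\Big(\phi''(I-\Pi)[w]\cdot[\varphi]+\frac{\phi'}g\,\Pi[w]\cdot\Pi[\varphi]\Big)\\
&\qquad=\int_0^T\Big(\int_\Omega\kappa F_1\cdot\varphi+\int_{\partial\Omega}F_2\cdot\varphi-\int_\Sigma\kappa F_3\cdot\varphi^+-\int_\cC\kappa F_4\cdot[\varphi]\Big).
\end{aligned}
\end{equation}

Next we rotate the unknown. Let $\mathsf s$ be the stereographic projection from $-e_*$, and let $\mathsf R:\R^2\to SO(3)$ be smooth with $\mathsf R(\mathsf s(\nu))e_*=\nu$. Cut off $\mathsf s(e/|e|)$ between $r=r_1$ and $r=2r_1$, extend it from $\cC$ to an element of $\cB$, and apply $\mathsf R$. This gives a field of rotations $R\in\cB$ with
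\[
[R]=0\ \text{ on }\Sigma,\qquad Re_*=e/|e|\ \text{ on }\cC\cap\{r\le r_1\}.
\]
Write $w=Rv$, and let $\Pi_*$ be the projection onto $e_*^\perp$. Near the front $\Pi[w]=R\,\Pi_*[v]$. The natural energy space is therefore
\[
\bV=\{v\in H^1:\ [v]=0\text{ on }\cD,\ \ r^{-3/4}\Pi_*[v]\in L^2(\cC)\},
\]
which depends neither on $t$ nor on $z$. Put
\[
Jv=\big(\partial v,\ r^{\delta-1}v;\ [v],\ r^{-3/4}\Pi_*[v]\big)\in L^2(\Omega)\times L^2(\cC).
\]
By \eqref{eq:H2}, $\|Jv\|$ is equivalent to $\|v\|_{\bV}+\|\partial_tv\|_{L^2}$. Replace $\varphi$ by $R\varphi$ in \eqref{eq:weak}. Since $\partial R\in\cA^{\delta-1}$ and $1/\mu\in\cA^0$, we arrive at the case $G=0$ of
\begin{equation}\label{eq:abs}
\int_0^T(\bA Jv,J\varphi)\,dt=\int_0^T\big(\ell(\varphi)+(G,J\varphi)\big)\,dt,\qquad\varphi\in C_c^\infty((0,T);\bV).
\end{equation}
Here $\bA$ is a symmetric matrix with entries in $\cA^0$ and $\cA^0(\cC)$, which is a smooth tame function of $(z,f,\mu)$. The functional $\ell$ is the right side of \eqref{eq:weak}, with $R^TF$ in place of $F$. We absorb $\kappa R^T$ into $F$ when we estimate it. By \eqref{eq:H1}, $\|\partial_t^j\ell\|_{\bV^*}\le C|F|_j$.

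\subsection{Existence of weak solutions}
We can write
\[
(\bA Jv,J\varphi)=-(Mv_t,\varphi_t)+\mathsf b(v,\varphi_t)+\mathsf b(\varphi,v_t)+\mathsf a(v,\varphi),
\]
where $M\ge c$, $\mathsf b$ is bounded on $\bV\times L^2$, and $\mathsf a$ is bounded and symmetric on $\bV$. By \eqref{eq:Gar}, \eqref{eq:H2} and the positivity of $\phi'/\mu$ near the front,
\[
\mathsf a(v,v)\ge c\|v\|_{\bV}^2-C\|v\|_{L^2}^2 .
\]
For $G=0$, equation \eqref{eq:abs} means that for $\varphi\in\bV$
\[
\frac d{dt}\big((Mv_t,\varphi)-\mathsf b(v,\varphi)\big)+\mathsf b(\varphi,v_t)+\mathsf a(v,\varphi)=\ell(\varphi).
\]
Let $v\in C^2([0,T];\bV)$ and evaluate this at $\varphi=v_t$. The two terms $\mathsf b(v_t,v_t)$ cancel, so
\[
\frac12\frac d{dt}\big((Mv_t,v_t)+\mathsf a(v,v)\big)\le\ell(v_t)+C\|Jv\|^2 .
\]
We integrate $\ell(v_t)$ by parts in time. If $G\ne0$, the component of $G$ paired with $\varphi_t$ contributes its time derivative as a source in $L^2$, and the other components are treated like $\ell$. Gronwall's inequality gives, when $v,v_t,\ell,G$ vanish at $t=0$,
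\begin{equation}\label{eq:energy}
\|Jv(t)\|^2\le C\int_0^t\big(\|\partial_t\ell\|_{\bV^*}^2+\|\partial_tG\|^2\big)\,dt' .
\end{equation}
The constant depends only on $|\bA|_1$, $T$ and the constants of coercivity.

Take a basis of $\bV$ and solve the Galerkin equations with zero initial values. The solutions are flat and satisfy \eqref{eq:energy}. Their $j$-th time derivatives satisfy the Galerkin equations with $\partial_t^j\ell$ and $G=-[\partial_t^j,\bA]Jv$. By induction and Gronwall's inequality, all time derivatives are bounded in $\bV$, uniformly in the dimension. The limit is a flat solution $v\in C^\infty([0,T];\bV)$ of \eqref{eq:abs}, and it is unique by \eqref{eq:energy}.

This also proves that $L$ is injective on $\cZ_0$. Indeed, let $Z\in\cZ_0$ and $LZ=0$. Then $\partial w\in\cA^{\delta-1}$ and $\Pi[w]=g\omega\in\cA^{1/2+\delta}(\cC)$, so $R^Tw\in C^\infty([0,T];\bV)$. In the derivation of \eqref{eq:weak}, the boundary term on $\{r=\eps\}$ is at most $C\eps^{\delta-1}\int_{r=\eps}|\varphi|$. By \eqref{eq:H1} it tends to zero along a sequence. Hence $w=0$, and $Z=0$ by \eqref{eq:go}.

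\subsection{Tangential estimates}
Let $\sT$ run through $\partial_t$ and a finite set of generators of the smooth vector fields on $\overline\Omega$ which are tangent to $\partial\Omega$, $\Sigma$ and $\Gamma$. We include them among the fields $\sD$. The flows of the spatial fields preserve $\bV$, and $J\sT=\sT J+c_{\sT}J$ with fixed $c_\sT\in\cA^0$.

Pull \eqref{eq:abs} back by a composition of such flows. The new coefficients and data are smooth functions of the flow parameters, with values in $C^\infty([0,T];L^\infty)$ and $C^\infty([0,T];\bV^*)$. By the estimates just proved, applied to difference quotients, the solution is smooth in these parameters. Thus $\sT^\alpha v\in C^\infty([0,T];\bV)$ for all $\alpha$. It solves \eqref{eq:abs} with a functional $\ell_\alpha$ such that $\|\partial_t\ell_\alpha\|_{\bV^*}\le C|F|_{|\alpha|+1}$, and with $G_\alpha$ a sum of terms
\[
\sT^\beta\bA\ J\sT^{\beta'}v,\qquad|\beta|+|\beta'|\le|\alpha|,\quad|\beta'|<|\alpha|,
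\]
multiplied by fixed coefficients in $\cA^0$. Put $\mathsf e_k(t)=\sum_{|\alpha|\le k}\|J\sT^\alpha v(t)\|$. Then \eqref{eq:energy} gives
\[
\mathsf e_k(t)^2\le C_k\int_0^t\Big(|F|_{k+1}^2+\sum_{j\le k}|\bA|_{k+1-j}^2\,\mathsf e_j^2\Big)dt' .
\]
The term $j=k$ is removed by Gronwall's inequality. Induction on $k$ and \eqref{eq:interp} then yield
\begin{equation}\label{eq:tan}
\sup_t\mathsf e_k\le C_k\big(|F|_{k+1}+|\bA|_{k+1}|F|_1\big).
\end{equation}
Since $w=Rv$, the norms $\sup_t\|\sT^\alpha(w,\partial w)\|_{L^2}$ satisfy tame estimates as well.

\subsection{Normal estimates}
In a collar of $\Sigma\cup\partial\Omega$ let $\partial_\nu$ be the derivative with respect to the signed distance, and let $\partial'$ be any derivative along its level sets or in time. The field $r\partial'$ is a combination of the $\sT$ with coefficients in $\cA^0$, since $r\partial_{\xi_1}=\sum_a(\xi_a/r)\,\xi_a\partial_{\xi_1}$. Every $\sD$ is such a combination of the $\sT$ and of $r\partial_\nu$. By \eqref{eq:Gar}, the coefficient of $\partial_\nu^2w$ in the bulk equation is invertible. We solve that equation for $r\partial_\nu^2w$, use $r\,\partial A\in\cA^0$, and obtain
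\begin{equation}\label{eq:normal}
\sD\,\partial w=\sum_{\sT}c^{\sT}\,\sT\partial w+c'\,\partial w+c''\,rF_1 .
\end{equation}
The coefficients $\mathbf c=(c^\sT,c',c'')\in\cA^0$ are smooth tame functions of $(z,f)$, and $rF_1\in\cA^{\delta-1}$ is square integrable in $x$.

Put $\mathsf f_k=\sum_{|\alpha|\le k}\sup_t\|\sD^\alpha\partial w\|_{L^2}$. In a word $\sD^\alpha$, move a letter which is not one of the $\sT$ to the right and apply \eqref{eq:normal}. This lowers the number of such letters, at the cost of shorter words. By induction on that number,
\[
\mathsf f_k\le C_k\Big(\sum_{|\alpha|\le k}\sup_t\|\sT^\alpha\partial w\|_{L^2}+\sum_{j<k}(1+|\mathbf c|_{k-j})(\mathsf f_j+|F|_j)\Big).
\]
With \eqref{eq:tan} and \eqref{eq:interp}, this gives tame estimates for all $\mathsf f_k$.

Sobolev's inequality on the sets $\{r\sim\varrho\}$, after the scaling $\xi\mapsto\xi/\varrho$, now shows that $\partial w\in\cA^{-1}$. Integration along rays gives $w\in\cA^{-\delta/2}$. In particular $w$ is smooth away from $E$. Define $\gamma,\omega$ by \eqref{eq:go}. Then \eqref{eq:weak} implies that $LZ=F$ pointwise away from $E$. Near the front the fourth equation reads
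\[
\omega=\big((Bw)^--\phi''\gamma e-F_4\big)/\phi' ,
\]
so $\omega\in\cA^{-1}(\cC)$. Hence $Z\in\cX^{-\delta/2}$.

By Lemma \ref{le:step}, $Z-\zeta H\in\cX^{\delta/2}$, where $H$ has exponent $0$. Let $w_H$ be its first component. Then $\nabla_\xi w_H$ is square integrable near $r=0$, because $\nabla w$ is. But $r\nabla_\xi w_H$ is a polynomial in $\log r$, so it must vanish. Thus $w_H$ is constant in $\xi$ on each side, and the two constants agree because the jump vanishes for $\xi_1<0$. This means that $\zeta H\in\cT^0$. Lemma \ref{le:step} with the weights $\delta/2,\delta$ gives $Z-\zeta H\in\cX^\delta$. So $Z\in\cZ_0$.

Every step came with a tame estimate. The family $L^{-1}$ is continuous by the identity $L_1^{-1}-L_2^{-1}=L_1^{-1}(L_2-L_1)L_2^{-1}$. Theorem \ref{th:NM}(a) completes the proof of Proposition \ref{pr:lin}. \qed

\section{Proof of Theorem \ref{th:exist}: Existence}\label{sec:exist}

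Let $\bar z,\bar q$ be as in Proposition \ref{pr:approx}. We consider $p=(z,f,q)$ near $\bar p=(\bar z,0,\bar q)$, with $z-\bar z$, $f$ and $q$ flat. Then $P(p)\in\cY_0$. We shall verify \eqref{eq:NM} for $x=(z,f)$.

\subsection{The corrected state}
Let $P'(p)$ be the component of $P(p)$ in $\cY^{1+\delta}$. Put
\[
\Delta=\cG_{1+\delta}P'(p),\qquad z^\sharp=z-\Delta,\qquad p^\sharp=(z^\sharp,f,q).
\]
By Lemma \ref{le:basic}(ii), $P(p^\sharp)\in\cK\oplus\cY^{1+2\delta}$. By Lemma \ref{le:32}, $\mu^\sharp=r^{-3/2}g^\sharp$ is a smooth tame function of $p$ with values in $\cA^0(\cC)$. At $p=\bar p$ we have $z^\sharp=\bar z$. So \eqref{eq:Gar} and \eqref{eq:hyp} hold at $p^\sharp$ for all $p$ near $\bar p$, and Proposition \ref{pr:lin} applies there. Moreover,
\begin{equation}\label{eq:sharp}
\begin{aligned}
P(p^\sharp)&=P(p)-\int_0^1D_zP(z-\theta\Delta,f,q)\Delta\,d\theta,\\
D_xP(p)-D_xP(p^\sharp)&=\int_0^1D_zD_xP(z-\theta\Delta,f,q)\{\Delta,\cdot\}\,d\theta .
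\end{aligned}
\end{equation}
Both right sides are obtained by applying to $P(p)$ a smooth tame family of linear maps.

\subsection{Variation of the front}
In this subsection $z$, $P$ and $L$ are evaluated at $p^\sharp$. Let
\[
Y=\zeta\,(1+f\,\partial_{\xi_1}\zeta)^{-1}\partial_{\xi_1}.
\]
For any function $k$, the derivative of $k\circ\Psi_f$ in the direction $\dot f$ is $\dot f\,Y(k\circ\Psi_f)$. Differentiate \eqref{eq:Pf} in $f$ while keeping $z\circ\Psi_f^{-1}$ fixed. Away from $E$ this gives
\begin{equation}\label{eq:good}
D_fP\,\dot f=\dot f\,YP-L(\dot f\,Yz)\qquad\text{for all }\dot f\in C^\infty(E).
\end{equation}
Here $Yz\in\cZ$ and $YP\in\cY_0^\delta$. Define
\[
U=L^{-1}(YP)\in\cZ_0,\qquad \Xi=Yz-U\in\cZ .
\]
By \eqref{eq:good} with $\dot f=1$ we have $L\Xi=-D_fP\,1\in\cY$. So by Lemma \ref{le:K}, $K[\Xi]$ is defined and is a smooth tame function of $p$. At $\bar p$ we have $U=0$, and \eqref{eq:32} gives $K[\Xi]=\frac32a$. This is positive by \eqref{eq:hyp}. Hence $K[\Xi]>0$ for $p$ near $\bar p$.

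Fix a cutoff $\zeta_1(\xi)$ equal to $1$ on the support of $\zeta$. For $F\in\cY_0$ put
\begin{equation}\label{eq:V}
\dot f=-\frac{K[L^{-1}F]}{K[\Xi]},\qquad \theta=\zeta_1\dot f,\qquad \dot z=L^{-1}F+\theta\,\Xi .
\end{equation}
These are flat, and by Lemma \ref{le:basic}(iv)
\[
L\dot z=F+\theta L\Xi+[L,\theta]\Xi\in\cY .
\]
By construction $K[\dot z]=0$, so $\dot z\in\cX_0$ by Lemma \ref{le:K}. Thus $\mathcal V(p)F=(\dot z,\dot f)$ is a smooth tame family of linear maps from $\cY_0$ to $\cX_0\times C^\infty(E)_0$. From \eqref{eq:good} and $YP=LU$ we find
\begin{align*}
D_xP(p^\sharp)\,\mathcal V(p)F&=F+L(\theta Yz)-L(\theta U)+\theta LU-L(\theta Yz)\\
&=F-[L,\theta]\,L^{-1}\big(YP(p^\sharp)\big).
\end{align*}
The last term is bilinear in $F$ and $P(p^\sharp)$. By Lemma \ref{le:basic}(iv) it is smooth tame with values in $\cY_0$. Together with \eqref{eq:sharp}, this proves \eqref{eq:NM}.

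\subsection{Conclusion}
Let $\chi_1$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Since $\bar q$ is flat, $q_\eps=\chi_1(t/\eps)\bar q$ tends to $\bar q$ in $C^\infty$ as $\eps\to0$. For small $\eps$, Theorem \ref{th:NM}(b) provides $z\in\bar z+\cX_0$ and a flat $f$ with $P(z,f,q_\eps)=0$. We restrict to $0\le t\le\eps$, where $q_\eps=0$, and replace $\Phi$ by its composition with $\Psi_f$. Then $z$ is a regular motion with the given data, and $\cP(z)=0$.

It remains to check the two inequalities. By Lemma \ref{le:32},
\begin{equation}\label{eq:two}
r^{-3/2}g\in\cA^0(\cC),\qquad r^{-1/2}(\sigma^2-|\tau|^2)\in\cA^0(\cD),
\end{equation}
and these functions tend to $a$ and $3\sigma\mathfrak za$ at the front. At $t=0$ the first one has a positive lower bound by (A2). Hence $a>0$. So the second one has a positive lower bound near $\Gamma$, and by (A2) also on the rest of $\cD$. Both functions have bounded time derivatives, so after reducing $T$ they have positive lower bounds on $[0,T]$.

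Therefore $y$ solves \eqref{eq:main} with $\cC(t)=\Phi_t(\cC)$, and (A2) and \eqref{eq:laws} hold. Condition (A3) at time $t$ is \eqref{eq:Gar}, which holds for small $T$ by continuity. Finally \eqref{eq:32} gives $\partial^2u\in\cA^{-1/2}$, so $u\in C^{1,1/2}(\overline Q_\pm)\cap H^2(Q_\pm)$. \qed

\section{Proof of Theorem \ref{th:uniq}: Uniqueness}\label{sec:uniq}

We use the variables in which the front of $y$ is at rest. Let $u,\tilde u$ be the two solutions. Put $w=\tilde u-u$, $j=[u]$, $\tilde j=[\tilde u]$ and
\[
\mathsf N(t)=\|w(t)\|_{L^2}^2+\|\partial w(t)\|_{L^2}^2 .
\]
We assume first that $\|w\|_{C^1}$ is small.

\subsection{The cohesive term}
The function $\psi(t,x,j)=\phi(t,x,|j|)-\sigma|j|$ is of class $C^{2,1}$ in $j$, and so is $\partial_t\psi$. The cohesive law can be written as
\[
\tau=\sigma\pi+\psi_j(j),\qquad|\pi|\le1,\qquad\pi\cdot j=|j|,
\]
and in the same way for $\tilde\tau,\tilde\pi,\tilde j$. We have $\pi=e$ on $\cC$ and $\pi=\tau/\sigma$ on $\cD$, so $\pi\in\cB(\Sigma)$. Since the functions in \eqref{eq:two} are bounded below,
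\begin{equation}\label{eq:log}
|g_t|\le Cg\ \text{ on }\cC,\qquad|\pi\cdot\pi_t|\le C(1-|\pi|^2)\ \text{ on }\Sigma .
\end{equation}
Define the nonnegative quantities
\[
\beta=|\tilde j|-\pi\cdot\tilde j,\qquad\tilde\beta=|j|-\tilde\pi\cdot j,\qquad\text{so that}\quad\beta+\tilde\beta=(\tilde\pi-\pi)\cdot[w].
\]
Let $\Theta$ be the antisymmetric matrix given by $\Theta v=(\pi_t\cdot v)\pi-(\pi\cdot v)\pi_t$, and put $D_t=\partial_t+\Theta$. Almost everywhere $\tilde\pi\cdot\tilde j_t=\partial_t|\tilde j|$ and $\tilde\pi\cdot\Theta\tilde j=0$. Therefore
\begin{equation}\label{eq:cov}
(\tilde\pi-\pi)\cdot D_t[w]=\partial_t\beta+D_t\pi\cdot\tilde j-(\tilde\pi-\pi)\cdot D_tj .
\end{equation}
Now $D_t\pi=(1-|\pi|^2)\pi_t+(\pi\cdot\pi_t)\pi$. By \eqref{eq:log},
\[
|D_t\pi\cdot\tilde j|\le C(1-|\pi|)|\tilde j|\le C\beta .
\]
On $\cD$ we have $j=0$. On $\cC$ we have $D_t\pi=0$ and $D_tj=g_t\pi$, so
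\[
|(\tilde\pi-\pi)\cdot D_tj|=|g_t|(1-\tilde\pi\cdot\pi)\le C\tilde\beta .
\]
For a large constant $\lambda$ it follows that
\begin{equation}\label{eq:key}
\sigma(\tilde\pi-\pi)\cdot(D_t+\lambda)[w]\ge\partial_t(\sigma\beta).
\end{equation}
For the remaining part of the traction put $\psi^{\rm rel}=\psi(\tilde j)-\psi(j)-\psi_j(j)\cdot[w]$, which is $O(|[w]|^2)$. Since $j_t$ is bounded and $\psi_{jj}$ is Lipschitz,
\begin{equation}\label{eq:psi}
\big(\psi_j(\tilde j)-\psi_j(j)\big)\cdot(D_t+\lambda)[w]=\partial_t\psi^{\rm rel}+O(|[w]|^2).
\end{equation}

\subsection{The relative energy}
Let
\[
\cR(t,x,p)=\cW(\partial u+p)-\cW(\partial u)-\cW_p(\partial u)\cdot p .
\]
Since $\partial_t\partial u$ is bounded, the explicit time derivative satisfies $|\cR_t|\le C|p|^2$. Below, $\cR$ and its derivatives are evaluated at $p=\partial w$. The difference of the two equations gives, for $\varphi\in H^1(Q_\pm)$,
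\[
\int_0^t\!\!\int_\Omega\cR_p\cdot\partial\varphi+\int_0^t\!\!\int_\Sigma(\tilde\tau-\tau)\cdot[\varphi]=\int_\Omega\cR_{p_0}\cdot\varphi\,\Big|_0^t .
\]
Extend $\Theta$ to an element of $\cB$ without jump, and take $\varphi=w_t+\Theta w+\lambda w$. We have $\cR_p\cdot\partial w_t=\frac d{dt}\cR-\cR_t$, and $\|\partial(\Theta w)\|_{L^2}^2\le C\mathsf N$ by \eqref{eq:H2}. With \eqref{eq:key} and \eqref{eq:psi} we obtain $\mathsf E(t)\le\mathsf E(0)+C\int_0^t\mathsf N$, where
\[
\mathsf E=\int_\Omega\big(\cR-\cR_{p_0}\cdot(w_t+\Theta w+\lambda w)\big)+\int_\Sigma(\sigma\beta+\psi^{\rm rel}).
\]
By Taylor's formula,
\[
\cR-\cR_{p_0}\cdot w_t=\tfrac12A^{ik}\partial_kw\cdot\partial_iw-\tfrac12A^{00}w_t\cdot w_t+O(|\partial w|^3)\qquad(1\le i,k\le3).
\]
So \eqref{eq:Gar} and \eqref{eq:H2} give $\mathsf E\ge c\mathsf N-C\|w\|_{L^2}^2$. Also $\|w(t)\|_{L^2}^2\le\mathsf N(0)+\int_0^t\mathsf N$ and $\beta\le2|[w]|$. Hence
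\[
\mathsf N(t)\le C\big(\mathsf N(0)+\|[w](0)\|_{L^1(\Sigma)}\big)+C\int_0^t\mathsf N,
\]
and Gronwall's inequality proves the stability estimate.

Finally, let $\tilde y$ be any strong solution with the same data. Let $t_*$ be the largest time up to which $(w,w_t)$ vanishes. If $t_*<T$, then $w$ is small in $C^1$ on a short interval after $t_*$. The estimate shows that $w=0$ there, which is a contradiction. \qed

\section{Construction of Admissible Data}\label{sec:data}

We prove Theorem \ref{th:data}, working in the variables of Section \ref{sec:results} with $\partial_t\Phi|_{t=0}=X$.

\subsection{Near the front}
The triple $z^*=(u^*,g^*,\pi)$ belongs to $\cX$. Only the first component of $\cP(z^*)$ can be nonzero, and it is smooth, so $\cP(z^*)\in\cY^2$. By Lemma \ref{le:basic}(ii), $\cP(z^*+\zeta S_{3/2})\in\cY^{1+2\delta}$. Lemma \ref{le:Borel} and the remark following it give
\[
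z_1=(u_1,g_1,e_1)\in z^*+\zeta S_{3/2}+\cX^{1+2\delta}
\]
such that $\cP(z_1)$ vanishes to infinite order on $E$, and such that $[u_1]=g_1e_1$ and $|e_1|=1$ near $E$. By Lemma \ref{le:32}, for small $r$ we have $g_1\ge\frac12r^{3/2}$ on $\cC$ and $|\tau_1^-|<\sigma$ on $\cD$.

Put $\zeta_\eps=\zeta(\xi/\eps)$ and restrict to $0\le t\le\eps^2$. On $\cC$ let
\[
k_\eps=(\eps^2+\eps^{1/4}t)(1-\zeta_{\eps/2}).
\]
Define $u_2$ by adding $\cE(k_\eps\pi)$, on the side $\Omega_+$, to $u^*+\zeta_\eps(u_1-u^*)$. Then $u_2-u^*\to0$ in $C^1$ as $\eps\to0$. The jump of $u_2$ vanishes on $\cD$, and on $\cC$ it equals
\[
j=\zeta_\eps g_1e_1+(g^*+k_\eps)\pi .
\]
Since $e_1=\pi+O(r^{1/2})$, for small $\eps$ the jump does not vanish on $\cC$, and $j/|j|=\pi+O(\eps^{1/2})$.

\subsection{The boundary and interface conditions}
We prescribe the traction
\[
\hat\tau=\phi'(|j|)\,j/|j|\ \text{ on }\cC,\qquad\hat\tau=\zeta_\eps\tau_1^-+(1-\zeta_\eps)\sigma\pi\ \text{ on }\cD .
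\]
Then $|\hat\tau|<\sigma$ on $\cD$. The two tractions of $u_2$ differ from $\hat\tau$ by smooth functions which are uniformly small and vanish to infinite order on $E$. By the implicit function theorem we can correct $\partial_\nu u_2^\pm$ on $\Sigma$, by functions with the same properties, so that both tractions equal $\hat\tau$.

The coefficient of $\partial_\nu^2u$ in the bulk equation is invertible. So we can successively correct $\partial_\nu^ku_2$ on $\Sigma$ and $\partial\Omega$, for $k\ge2$, in such a way that the bulk residual vanishes to infinite order on these surfaces. The corrections vanish to infinite order on $E$, because the residual of $u_2$ does and the derivatives of $u_2$ grow at most like powers of $1/r$. Borel's lemma in the normal variable, with thin cutoffs, realizes all the corrections by one function, which is smooth on $\overline Q_\pm$, small in $C^1$, and zero on $\Sigma$. We obtain a regular motion which satisfies all boundary and interface conditions. Its bulk residual is smooth and vanishes to infinite order on $\Sigma\cup\partial\Omega$.

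\subsection{The compatibility conditions}
Since $A^{00}$ is invertible, we can successively correct $\partial_t^ku|_{t=0}$, for $k\ge2$, so that the bulk residual becomes flat. These corrections vanish to infinite order on $\Sigma\cup\partial\Omega$. Their Borel sum in $t$ therefore changes neither the data nor the boundary and interface conditions. This proves (A1). Condition (A2) holds by construction, and (A3) holds for small $\eps$ by stability.

Finally let $V>0$ and $\partial_tg^*\ge0$ in the original variables. At $t=0$ the rate of opening is $(\partial_t-X\cdot\nabla)|j|$. Where $\zeta_\eps=1$, the term $g_1e_1$ contributes $\frac32Vr^{1/2}(1+o(1))$. The term $k_\eps\pi$ is present there only for $r\sim\eps$, and it contributes at least $-C\eps$. On the rest of $\cC$ we have $\zeta_{\eps/2}=0$, and the rate is at least $\frac12\eps^{1/4}-C\eps^{1/2}$. This gives \eqref{eq:mono} for small $\eps$. \qed

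\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, \emph{Comm. Partial Differential Equations} 14 (1989), 173--230.

\bibitem{Bar} G. I. Barenblatt, The mathematical theory of equilibrium cracks in brittle fracture, \emph{Adv. Appl. Mech.} 7 (1962), 55--129.

\bibitem{CCF} L. Caffarelli, F. Cagnetti and A. Figalli, Optimal regularity and structure of the free boundary for minimizers in cohesive zone models, \emph{Arch. Ration. Mech. Anal.} 237 (2020), 299--345.

\bibitem{Co} M. Comninou, The interface crack, \emph{J. Appl. Mech.} 44 (1977), 631--636.

\bibitem{CS} D. Coutand and S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, \emph{Arch. Ration. Mech. Anal.} 206 (2012), 515--616.

\bibitem{CF} V. Crismale and M. Friedrich, Quasistatic evolution of cohesive-type fracture, arXiv:2607.02261.

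\bibitem{Da} C. M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Ration. Mech. Anal.} 70 (1979), 167--179.

\bibitem{DFT} G. Dal Maso, G. A. Francfort and R. Toader, Quasistatic crack growth in nonlinear elasticity, \emph{Arch. Ration. Mech. Anal.} 176 (2005), 165--225.

\bibitem{DL} G. Dal Maso and C. J. Larsen, Existence for wave equations on domains with arbitrary growing cracks, \emph{Rend. Lincei Mat. Appl.} 22 (2011), 387--408.

\bibitem{DLT} G. Dal Maso, C. J. Larsen and R. Toader, Existence for constrained dynamic Griffith fracture with a weak maximal dissipation condition, \emph{J. Mech. Phys. Solids} 95 (2016), 697--707.

\bibitem{DZ} G. Dal Maso and C. Zanini, Quasi-static crack growth for a cohesive zone model with prescribed crack path, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 137 (2007), 253--279.

\bibitem{Do} S. Donaldson, Deformations of multivalued harmonic functions, \emph{Q. J. Math.} 72 (2021), 199--235.

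\bibitem{Dug} D. S. Dugdale, Yielding of steel sheets containing slits, \emph{J. Mech. Phys. Solids} 8 (1960), 100--104.

\bibitem{Fr} L. B. Freund, \emph{Dynamic Fracture Mechanics}, Cambridge University Press, 1990.

\bibitem{Ha} R. S. Hamilton, The inverse function theorem of Nash and Moser, \emph{Bull. Amer. Math. Soc.} 7 (1982), 65--222.

\bibitem{HKM} T. J. R. Hughes, T. Kato and J. E. Marsden, Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity, \emph{Arch. Ration. Mech. Anal.} 63 (1977), 273--294.

\bibitem{Ko} V. A. Kondrat'ev, Boundary value problems for elliptic equations in domains with conical or angular points, \emph{Trudy Moskov. Mat. Obshch.} 16 (1967), 209--292.

\bibitem{LS} C. J. Larsen and V. Slastikov, Dynamic cohesive fracture: models and analysis, \emph{Math. Models Methods Appl. Sci.} 24 (2014), 1857--1875.

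\bibitem{LWX} H.-L. Li, Y. Wang and Z. Xin, On the vacuum free boundary problem of the viscous Saint-Venant system for shallow water in two dimensions, arXiv:2309.01197.

\bibitem{MP} V. G. Maz'ya and B. A. Plamenevskii, Estimates in $L_p$ and in H\"older classes and the Miranda--Agmon maximum principle for solutions of elliptic boundary value problems in domains with singular points on the boundary, \emph{Math. Nachr.} 81 (1978), 25--82.

\bibitem{NS} M. Negri and R. Scala, Existence, energy identity and higher time regularity of solutions to a dynamic visco-elastic cohesive interface model, arXiv:2007.08174.

\bibitem{OP} M. Ortiz and A. Pandolfi, Finite-deformation irreversible cohesive elements for three-dimensional crack-propagation analysis, \emph{Internat. J. Numer. Methods Engrg.} 44 (1999), 1267--1282.

\bibitem{Sc} D. G. Schaeffer, A stability theorem for the obstacle problem, \emph{Adv. Math.} 17 (1975), 34--47.

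\bibitem{SN} Y. Shibata and G. Nakamura, On a local existence theorem of Neumann problem for some quasilinear hyperbolic systems of 2nd order, \emph{Math. Z.} 202 (1989), 1--64.

\bibitem{TZ} M. Thomas and C. Zanini, Cohesive zone-type delamination in visco-elasticity, \emph{Discrete Contin. Dyn. Syst. Ser. S} 10 (2017), 1487--1517.

\bibitem{Ti} T. C. T. Ting, \emph{Anisotropic Elasticity: Theory and Applications}, Oxford University Press, 1996.

\bibitem{Ze} E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems, I, \emph{Comm. Pure Appl. Math.} 28 (1975), 91--140.

\end{thebibliography}

\end{document}
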